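\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\bt}{\mathbb{T}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The Lebesgue decomposition of Riesz products]
{Martingales, cocycles, and the Lebesgue decomposition of Riesz products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the theory of lacunary Fourier series, it is a long-standing problem to
decide when two Riesz products $\prod p_n$ and $\prod q_n$ with the same
frequencies are equivalent, and when they are mutually singular. We solve it
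for all frequencies with $\lambda_{n+1}\geq3\lambda_n$ and all coefficients in
the closed unit disk. The two measures are equivalent on the set where
$\sum (p_n-q_n)^2/(p_n+q_n)^2$ converges, and singular on its complement.
\par
We show that both sets may carry mass, so Kakutani's dichotomy fails for Riesz
products. We also answer Fan's question on random phases, negatively in both
directions, and we obtain criteria for equivalence with sharp exponents.
\end{abstract}
\maketitle
\tableofcontents

\section{INTRODUCTION}

Our purpose is to apply martingale methods to a problem of classical
harmonic analysis. The model for the problem is Kakutani's theorem \cite{Kak}.
Two infinite product measures with equivalent factors are either equivalent or
mutually singular, and a numerical series decides which. The factors of a Riesz
product are uncorrelated but not independent, and two questions arise.
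(a)~What is the necessary and sufficient condition for two Riesz products to be
equivalent, or to be singular? (b)~Are these the only two possibilities?
We answer both.

\subsection{Riesz products}
Fix positive integers $\lambda_1,\lambda_2,\dots$ with
$\lambda_{n+1}\geq3\lambda_n$. For a complex sequence $a=(a_n)$ with
$|a_n|\leq1$, the partial products of
\begin{equation}\label{riesz}
\mu_a=\prod_{n\geq1}\bigl(1+\Re(a_ne^{i\lambda_nx})\bigr)
\end{equation}
converge weak$^*$ to a probability measure on $\bt=\br/2\pi\bz$. Let $\mu_b$ be
a second such measure. We write $\sim$ for mutual absolute continuity and
$\perp$ for mutual singularity.

Zygmund \cite{Zyg} settled the case $b=0$. Peyri\`ere \cite{Pey} and Brown and
Moran \cite{BM} proved that $\mu_a\perp\mu_b$ if $\sum|a_n-b_n|^2=\infty$. When
the sum is finite and $\sup|a_n|<1$, the measures are equivalent. So the
difficulty lies with coefficients near the unit circle, where the factors
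almost vanish. There, equivalence is known if
$\sum|a_n-b_n|^2/(2-|a_n+b_n|)<\infty$ (see \cite{BM}, \cite{Rit}), and, by a
theorem of Parreau \cite{Par}, if $|a_n|=|b_n|$ and $a-b\in\ell^2$. Further
sufficient conditions are in \cite{Pey} and \cite{KS}.

The closest earlier work is that of Kilmer and Saeki \cite{KS}. Put
\[
c_n=\tfrac12(a_n+b_n),\qquad\varepsilon_n=|a_n-b_n|,\qquad s_n=1-|c_n|,
\]
and let $t_n$ be the length of the component of $a_n-b_n$ in the direction of
$c_n$ (in any direction if $c_n=0$). Multiply $a_n$ and $b_n$ by
$e^{i\omega_n}$, where the $\omega_n$ are independent and uniformly
distributed. The resulting random measures $\mu_{a,\omega}$ and
$\mu_{b,\omega}$ are almost surely equivalent if
\begin{equation}\label{KS}
\sum_n\Bigl(\varepsilon_n^2+\frac{t_n^2}{\sqrt{s_n}}\Bigr)<\infty,
\end{equation}
and almost surely singular otherwise; see also Remark \ref{random}. (Terms with
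$a_n=b_n$ are always read as $0$.) Kilmer and Saeki also showed that \eqref{KS}
implies $\mu_a\sim\mu_b$ when $\sum(\lambda_n/\lambda_{n+1})^2<\infty$. Fan
asked whether, for all frequencies,
\begin{equation}\label{fan}
\mu_{a,\omega}\sim\mu_{b,\omega}\ \text{almost surely}
\quad\Longleftrightarrow\quad\mu_a\sim\mu_b.
\end{equation}
This question is recorded in Kahane's account \cite{Kah} of the subject.
Problem (a) is listed as unsolved in the survey \cite{Fan}.

\subsection{Examples}
Two examples show what a solution has to account for. Let
$0\leq\varepsilon_n\leq1$. We prove in Section \ref{Div} that
\begin{align*}
\prod(1+\cos4^nx)\sim\prod\bigl(1+(1-\varepsilon_n)\cos4^nx\bigr)
&\iff\sum\varepsilon_n^{5/4}<\infty,\\
\prod(1-\cos4^nx)\sim\prod\bigl(1-(1-\varepsilon_n)\cos4^nx\bigr)
&\iff\sum\varepsilon_n^{2}<\infty.
\end{align*}
In both cases \eqref{KS} reads $\sum\varepsilon_n^{3/2}<\infty$. Hence both
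implications in \eqref{fan} are false.

For the second example, take
\begin{equation}\label{half}
\begin{aligned}
\mu_a&=\prod_{n\text{ not a square}}\bigl(1+\cos(4^n+1)x\bigr)
\prod_{j\geq1}\bigl(1-\cos4^{j^2}x\bigr),\\
\mu_b&=\prod_{n\text{ not a square}}\bigl(1+\cos(4^n+1)x\bigr)
\prod_{j\geq1}\bigl(1-(1-j^{-2/3})\cos4^{j^2}x\bigr).
\end{aligned}
\end{equation}
We prove in Section \ref{Dic} that these measures are equivalent on the half
circle $\{\cos x<0\}$ and singular on the other half, and that both charge both
halves. So the answer to (b) is no. We know of no earlier counterexample.

\subsection{Martingales}
The random walk picture below follows the paper \cite{DJ} of Dutkay and Jorgensen. They read a
product of filters along the orbits of a finite-to-one map as the law of a
random walk through the preimages \cite[Sections 5, 6 and 8]{DJ}. They compare
two such laws by means of cocycles, which live on the absolutely continuous
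part of the Lebesgue decomposition \cite[Theorem 7.2]{DJ}.

Let $p_n$ and $q_n$ be the factors of $\mu_a$ and $\mu_b$. If each
$B_n=\lambda_{n+1}/\lambda_n$ is an integer, then $\mu_a$ describes a walk of
this kind. Given $\lambda_{n+1}x$, the point $\lambda_nx$ is chosen among its
$B_n$ preimages with probabilities $p_n/B_n$. The cocycle $\prod q_n/p_n$ is a
martingale along the walk.

For general frequencies there is no such map, and no filtration that makes the
cocycle a martingale. We show that the martingale argument survives with
errors. The interaction between the steps $k<n$ is
$O((2/3)^{n-k}\varepsilon_k\varepsilon_n)$, which is summable precisely in the
range left open by \cite{Pey} and \cite{BM}.

\subsection{The general theory}
Define
\begin{equation}\label{E}
d_n=\frac{p_n-q_n}{p_n+q_n},\qquad
E=\Bigl\{x\in\bt\Bigm|\sum_nd_n(x)^2<\infty\Bigr\}.
\end{equation}
Our main result, Theorem \ref{main}, says that $\mu_a$ and $\mu_b$ are
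equivalent on $E$ and singular off $E$, with no further hypothesis. It is
analogous to the criterion of Kabanov, Liptser and Shiryaev \cite{KLS} for
measures on a filtered space. Their criterion uses conditional expectations,
and in their generality it cannot be replaced by one involving only the values
along the path. For Riesz products this is possible because of a uniform
non-concentration property, Lemma \ref{small}.

We then derive numerical criteria. When $\lambda_n$ divides $\lambda_{n+1}$, one
series decides between equivalence and singularity (Theorem \ref{divisible}).
When $\lambda_{n+1}\geq B\lambda_n$, equivalence follows from
$a-b\in\ell^\alpha$ with $\alpha=\frac12(3-\log_B2)$, and this exponent is best
possible for every integer $B\geq3$ (Theorem \ref{lp} and Corollary
\ref{sharp}). Finally, \eqref{KS} is the exact criterion when
$\sum(\lambda_n/\lambda_{n+1})^3<\infty$, and this growth condition is sharp
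(Theorem \ref{cube}). The proofs do not depend on the results quoted above.

\section{POLYNOMIALS AND MEASURES ON THE CIRCLE}

We use the following notation.
\begin{itemize}
\item $\mathrm{d}x$ is normalized Haar measure and $\|\cdot\|_1$ is its $L^1$
norm. The distance from $x$ to $0$ in $\bt$ is $|x|$, the length of an arc $J$
is $|J|$, and $I(y,r)=\{x\mid|x-y|\leq r\}$.
\item A \emph{polynomial} is a trigonometric polynomial. A \emph{frequency} of
a measure is an integer at which its Fourier coefficient is not zero.
\item A \emph{Riesz product} is any measure of the form \eqref{riesz}.
Coefficients may vanish.
\item $W_z(u)=1+\Re(ze^{iu})$. Thus $p_n(x)=W_{a_n}(\lambda_nx)$,
$q_n(x)=W_{b_n}(\lambda_nx)$, and $m_n:=\frac12(p_n+q_n)$ is the $n$-th factor
of $\mu_c$.
\item $P_n=p_1\cdots p_n$ and $Q_n=q_1\cdots q_n$, with $P_0=Q_0=1$. The
\emph{tail} $\mu_a^{(n)}$ is obtained by replacing $a_1,\dots,a_n$ by $0$, so
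that $\mu_a=P_n\mu_a^{(n)}$.
\item The constants in $\lesssim$ and $\asymp$, and those called $C$, are
absolute unless we say otherwise.
\end{itemize}

\subsection{Frequencies}
We have $\deg P_n<\frac32\lambda_n\leq\frac12\lambda_{n+1}$, and the nonzero
frequencies of $\mu_a^{(n)}$ have modulus at least $\lambda_{n+1}$. Hence, for a
polynomial $F$ and $n\geq0$,
\begin{equation}\label{cut}
\int F\dd\mu_a=\int FP_n\dd x,\quad(\deg F\leq\tfrac12\lambda_{n+1}).
\end{equation}
For an integer $M\geq1$ put
\[
\kappa_M(x)=\Bigl|\frac1M\sum_{k=0}^{M-1}\Bigl(1-\frac1M\Bigr)^ke^{ikx}\Bigr|^4.
\]
Summing the geometric series, and using $(1-1/M)^M\leq1/e$, we get
\begin{equation}\label{kernel}
0\leq\kappa_M\leq1,\qquad\deg\kappa_M\leq2(M-1),\qquad
\kappa_M(x)\asymp(1+M|x|)^{-4}.
\end{equation}
In particular $\int\kappa_M\dd x\asymp1/M$. The first lemma is standard; part
(ii) is a form of Bohr's inequality.

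\begin{lemma}\label{gap}
Let $L\geq1$.

\textup{(i)} If a probability measure $\nu$ has no nonzero frequency of modulus
less than $L$, then $\nu(J)\lesssim|J|+1/L$ for every arc $J$.

\textup{(ii)} Suppose that a signed measure $\sigma$ has no frequency of
modulus less than $L/2$, and that $|\sigma|(J)\leq A(|J|+1/L)$ for every arc
$J$. Then
\[
\Bigl|\int F\dd\sigma\Bigr|\lesssim\frac AL\|F'\|_1,\quad(F\in C^1(\bt)).
\]
\end{lemma}

\begin{proof}
(i) With $M=\lceil L/2\rceil$ we have
$\int\kappa_M(x-y)\dd\nu(x)=\int\kappa_M\dd x\lesssim1/L$ for all $y$. So arcs
of length $1/L$ have mass $\lesssim1/L$. Cover $J$ by such arcs.

(ii) Let $M=\lceil L/4\rceil$ and $K=\kappa_M/\int\kappa_M\dd x$. Then
$\int K*F\dd\sigma=0$. For $h\in\bt$,
\[
\int|F(x)-F(x-h)|\dd|\sigma|(x)\lesssim\int|F'(y)|\,|\sigma|(I(y,|h|))\dd y
\lesssim A(|h|+1/L)\|F'\|_1.
\]
Integrate against $K(h)\dd h$, and use $\int|h|K(h)\dd h\lesssim1/L$.
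\end{proof}

\subsection{The mass of small arcs}
A Riesz product need not be a doubling measure. But at no scale can it
concentrate on a small part of an arc.

\begin{lemma}\label{small}
Suppose $\lambda_{n+1}\geq B\lambda_n$ for all $n$, where $B\geq3$, and put
$\gamma=1-\log_B2$. Let $\nu$ be a Riesz product and $0<\eta\leq1$. Then
\begin{gather}
\nu(I(y,\eta r))\lesssim\eta^\gamma\int\Bigl(1+\frac{|x-y|}r\Bigr)^{-4}\dd\nu(x),
\quad(y\in\bt,\ 0<r\leq1),\label{small1}\\
\nu\{x\mid|\lambda_nx-u|\leq\eta\}\lesssim\eta^\gamma,\quad(u\in\bt,\ n\geq1).
\label{small2}
\end{gather}
\end{lemma}

\begin{proof}
Translates of Riesz products are Riesz products, so we may take $y=0$ and
$\nu=\mu_a$. Put $M=\lceil1/r\rceil$ and $M'=\lceil1/(\eta r)\rceil$, so that
$M/M'\asymp\eta$. Let $k\leq l$ be the least nonnegative integers with
$\lambda_{k+1}\geq8M$ and $\lambda_{l+1}\geq8M'$. If $l>k$, then
$B^{l-k-1}\leq\lambda_l/\lambda_{k+1}\leq M'/M$. In all cases, therefore,
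$2^{l-k}\leq2(M'/M)^{1-\gamma}$.

The polynomial $F=\kappa_MP_k$ is nonnegative and has degree at most $14M$.
Its Fourier coefficients are bounded by its mean, so by \eqref{cut}
\[
\sup F\leq29M\int F\dd x=29M\int\kappa_M\dd\nu.
\]
Using \eqref{cut} again, and $P_l\leq2^{l-k}P_k$, we obtain
\[
\nu(I(0,\eta r))\lesssim\int\kappa_{M'}\kappa_M\dd\nu
=\int\kappa_{M'}\kappa_MP_l\dd x
\lesssim\frac{2^{l-k}}{M'}\sup F
\lesssim\Bigl(\frac M{M'}\Bigr)^\gamma\int\kappa_M\dd\nu.
\]
This is \eqref{small1}. For \eqref{small2}, take $r=1/\lambda_n$ and sum over
the solutions $y$ of $\lambda_ny=u$, noting that
$\sum_y(1+\lambda_n|x-y|)^{-4}\lesssim1$.
\end{proof}

In particular, Riesz products have no atoms, and we may ignore the countably
many zeros of the factors. So changing finitely many coefficients produces an
equivalent measure. Also, $(Q_N/P_N)\mu_a=Q_N\mu_a^{(N)}$ is the Riesz product
with coefficients $b_1,\dots,b_N,a_{N+1},\dots$. Hence
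\begin{equation}\label{hybrid}
\int\frac{Q_N}{P_N}\dd\mu_a=1,\qquad
\frac{Q_N}{P_N}\,\mu_a\longrightarrow\mu_b\quad\text{weak}^*.
\end{equation}

For the examples we need one exact order of magnitude.

\begin{lemma}\label{rho}
Let $B\geq3$ be an integer and $\phi\in\bt$. Put
\[
\rho_\phi=\prod_{l\geq1}\bigl(1+\cos(B^lu+\phi)\bigr),\qquad w=1+\cos\phi,
\qquad I_k=I(0,\pi B^{-k}),\quad(k\geq0).
\]
If $w'\geq w$ and $w'>0$, then $\rho_\phi(I_k)\lesssim(w'/B)^k$. If $w>\pi/B$,
then $\rho_\phi(I_k)\asymp(w/B)^k$. The constants depend on $B$, $w$ and $w'$.
\end{lemma}

\begin{proof}
Let $k\geq1$. The product over $l\geq k$ is a probability measure without atoms
and with period $2\pi B^{-k}$, so it gives $I_k$ the mass $B^{-k}$. On $I_k$,
the factor with index $l<k$ differs from $w$ by at most $\pi B^{l-k}$. So the
product of these $k-1$ factors is at most
$(w')^{k-1}\prod_{j\geq1}(1+\pi B^{-j}/w')$. When $w>\pi/B$, it is at least
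$w^{k-1}\prod_{j\geq1}(1-\pi B^{-j}/w)$.
\end{proof}

\subsection{A pair of factors}
If $W_z$ attains its minimum at $u'$, then
\begin{equation}\label{shape}
W_z(u)=1-|z|+|z|\bigl(1-\cos(u-u')\bigr)\asymp1-|z|+|u-u'|^2.
\end{equation}
Choose a minimum point $u_n$ of $W_{c_n}$ such that
$t_n=|W_{a_n}(u_n)-W_{b_n}(u_n)|$, and put $v_n(x)=|\lambda_nx-u_n|$. If
$a_n=b_n$, then $d_n=0$. Otherwise $s_n>0$ and $d_n$ is smooth. Always
$|d_n|\leq1$, and
\begin{equation}\label{pd}
p_n|d_n|\leq|p_n-q_n|\leq\varepsilon_n,\qquad
p_nd_n=\tfrac12(p_n-q_n)+m_nd_n^2.
\end{equation}

\begin{lemma}\label{pair}
If $a_n\neq b_n$, then $t_n\leq\min(\varepsilon_n,2s_n)$ and
\[
m_n\asymp s_n+v_n^2,\qquad
\bigl||p_n-q_n|-t_n\bigr|\leq\varepsilon_nv_n,\qquad
\varepsilon_n^2+m_nd_n^2\asymp\varepsilon_n^2+\frac{t_n^2}{m_n}.
\]
\end{lemma}

\begin{proof}
The bound on $t_n$ follows from $|p_n-q_n|\leq\min(\varepsilon_n,2m_n)$. The
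first displayed relation is \eqref{shape}. The second holds because
$W_{a_n}-W_{b_n}$ has Lipschitz constant $\varepsilon_n$. The third follows
from the second, since $m_nd_n^2=(p_n-q_n)^2/4m_n$ and $v_n^2\lesssim m_n$.
\end{proof}

\section{AN APPROXIMATE SUPERMARTINGALE}

To first order, $\log(P_N/Q_N)$ is $2\sum_{n\leq N}d_n$. We want to bound this
sum from above on $E$, with respect to $\mu_a$. In a filtered space one would
use an exponential supermartingale. Its substitute here is the product
$\prod f(d_n)$, where
\[
f(d)=1+\theta d-\tfrac14d^2,\qquad0<\theta\leq\tfrac14.
\]
Note that $\frac12\leq f\leq\frac54$ on $[-1,1]$.

\begin{theorem}\label{super}
There are absolute constants $\theta\in(0,\frac14]$ and
$\varepsilon_*\in(0,1]$ such that, if
$\sum\varepsilon_n^2\leq\varepsilon_*^2$, then
\[
\int\prod_{n\leq N}f(d_n)\dd\mu_a\leq C,\quad(N\geq1).
\]
\end{theorem}

In this section we assume $\varepsilon_n\leq1$ for all $n$. We choose $\theta$
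at the end, and no constant before that point depends on it. Put
\[
g_n=p_nf(d_n),\qquad e_n=g_n-p_n,\qquad\Psi_n=g_1\cdots g_n,\qquad
H_n=\max_{0\leq k\leq n}\|\Psi_k\|_1,
\]
with $\Psi_0=1$.

\begin{lemma}\label{regular}
\textup{(i)} We have $|e_n|\leq\varepsilon_n/2$ and $0\leq g_n\leq5/2$. The
variation of $e_n$ over an arc of length $2\pi/\lambda_n$ is at most
$6\varepsilon_n$.

\textup{(ii)} The functions $\sqrt{g_n}$ and $g_n$ have Lipschitz constants
$\lesssim\lambda_n$.

\textup{(iii)} We have $\|\Psi_n'\|_1\lesssim\lambda_nH_n$. If $\bt$ is divided
into $L\geq\lambda_n$ equal arcs $J$, then
\begin{equation}\label{cells}
\sum_J\sup_J\Psi_k\lesssim LH_n,\quad(0\leq k\leq n).
\end{equation}
\end{lemma}

\begin{proof}
(i) We have $|e_n|\leq\frac12p_n|d_n|$, and \eqref{pd} applies. As a function
of $u=\lambda_nx$, $e_n$ is a quotient of polynomials of degree at most $3$.
Unless it is constant, it takes each value at most six times in a period. So
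its variation is at most six times its oscillation.

(ii) We can write $W_z(u)=|z_0+z_1e^{iu}|^2$ with $|z_0|^2+|z_1|^2=1$. So
$\sqrt{p_n}$ and $\sqrt{q_n}$ are $\lambda_n$-Lipschitz. Now
$\sqrt{g_n}=\Phi(\sqrt{p_n},\sqrt{q_n})$, where
\[
\Phi(X,Y)=X\,f\Bigl(\frac{X^2-Y^2}{X^2+Y^2}\Bigr)^{1/2}.
\]
This function is positively homogeneous of degree one and smooth off the
origin, with gradient bounded uniformly in $\theta$. This proves the claim for
$\sqrt{g_n}$, and the claim for $g_n$ follows from (i).

(iii) By the product rule,
\[
\|\Psi_n'\|_1\lesssim\sum_{k\leq n}\lambda_k(5/2)^{n-k}\|\Psi_{k-1}\|_1
\leq\lambda_nH_n\sum_{k\leq n}(5/6)^{n-k}.
\]
The supremum of $\Psi_k$ on $J$ is at most its mean on $J$ plus its variation
on $J$. So the sum in \eqref{cells} is at most
$L\|\Psi_k\|_1+2\pi\|\Psi_k'\|_1$.
\end{proof}

By \eqref{pd}, the increment $e_n$ splits into three terms:
\begin{equation}\label{split}
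e_n=\tfrac\theta2(p_n-q_n)+\theta m_nd_n^2-\tfrac14p_nd_n^2.
\end{equation}
The next lemma shows that the first term is almost a martingale difference.
The one after it shows that the third term absorbs the second. In both lemmas,
$\nu$ is a Riesz product whose first $n$ coefficients vanish. By Lemma
\ref{gap}(i),
\begin{equation}\label{nuarc}
\nu(J)\lesssim|J|+1/\lambda_n\quad\text{for every arc }J.
\end{equation}

\begin{lemma}\label{drift}
We have
\[
\Bigl|\int\Psi_{n-1}(p_n-q_n)\dd\nu\Bigr|\lesssim
H_{n-1}\sum_{k<n}(2/3)^{n-k}\varepsilon_k\varepsilon_n.
\]
\end{lemma}

\begin{proof}
For $0\leq k<n$ let $\sigma_k=p_{k+1}\cdots p_{n-1}(p_n-q_n)\nu$. All
frequencies of $(p_n-q_n)\nu$ have modulus at least $\lambda_n$, so those of
$\sigma_k$ have modulus greater than $\lambda_n/2$. Moreover
$|\sigma_k|\leq2^{n-k}\varepsilon_n\nu$. By telescoping,
\[
\Psi_{n-1}=P_{n-1}+\sum_{k=1}^{n-1}\Psi_{k-1}e_k\,p_{k+1}\cdots p_{n-1}.
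\]
Since $\sigma_0(\bt)=0$, the integral in the lemma equals
$\sum_{k=1}^{n-1}\int\Psi_{k-1}e_k\dd\sigma_k$. Divide $\bt$ into $\lambda_k$
equal arcs $J$. Lemma \ref{regular} gives
\[
\|(\Psi_{k-1}e_k)'\|_1\lesssim\varepsilon_k\|\Psi_{k-1}'\|_1
+\varepsilon_k\sum_J\sup_J\Psi_{k-1}\lesssim\varepsilon_k\lambda_kH_{n-1}.
\]
By \eqref{nuarc} and Lemma \ref{gap}(ii) with $L=\lambda_n$, the $k$-th term is
$\lesssim2^{n-k}\varepsilon_n\varepsilon_k(\lambda_k/\lambda_n)H_{n-1}$ in
modulus. Finally, $\lambda_k/\lambda_n\leq3^{k-n}$.
\end{proof}

\begin{lemma}\label{absorb}
There is an absolute constant $D\geq1$ such that
\[
\int\Psi_{n-1}m_nd_n^2\dd\nu\leq D\int\Psi_{n-1}p_nd_n^2\dd\nu
+C\varepsilon_n^2H_{n-1}.
\]
\end{lemma}

\begin{proof}
We may assume $a_n\neq b_n$. We drop the index $n$ from
$p,q,m,d,\varepsilon,s,t,v,\lambda$, and write $\Psi=\Psi_{n-1}$, $H=H_{n-1}$,
$\tau=\Psi\nu$ and $\gamma=1-\log_32$. By \eqref{cells} and \eqref{nuarc},
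$\tau(\bt)\lesssim H$.

\emph{Step 1: non-concentration for $\tau$.} We claim that, for $u'\in\bt$ and
$\eta,\delta\in(0,1]$,
\begin{equation}\label{tau}
\tau\{|\lambda x-u'|\leq\eta\delta\}\lesssim
\eta^\gamma\Bigl(\int\Bigl(1+\frac{|\lambda x-u'|}\delta\Bigr)^{-4}\dd\tau(x)
+\delta^2H\Bigr).
\end{equation}
Let $y$ run over the solutions of $\lambda y=u'$. The arcs
$J_y=I(y,\pi/\lambda)$ divide $\bt$ into $\lambda$ equal parts, and
$|\lambda x-u'|=\lambda|x-y|$ on $J_y$. Put $r=\delta/\lambda$. Let $S_y$ be
the supremum of $\Psi$ on $I(y,\eta r)\subset J_y$. By \eqref{small1}, the left
side of \eqref{tau} is
\begin{equation}\label{tau2}
\lesssim\eta^\gamma\sum_yS_y\int\Bigl(1+\frac{|x-y|}r\Bigr)^{-4}\dd\nu(x).
\end{equation}
By \eqref{nuarc}, the integral over $\bt\setminus J_y$ is
$\lesssim\lambda^{-1}\sum_{j\geq1}(\delta/j)^4$. By \eqref{cells}, these parts
contribute $\lesssim\delta^4H$ to the sum in \eqref{tau2}.

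Let $L_y$ be the Lipschitz constant of $\sqrt\Psi$ on $J_y$. Since
$\sqrt{g_k}\leq2$, the product rule and Lemma \ref{regular}(ii) give
\[
L_y\lesssim\lambda\sum_{k<n}(2/3)^{n-k}\sup_{J_y}\sqrt{\Psi_{k-1}}.
\]
By the Schwarz inequality and \eqref{cells}, $\sum_yL_y^2\lesssim\lambda^3H$.
For $x\in J_y$ we have
\[
S_y\leq2\Psi(x)+2L_y^2(r+|x-y|)^2.
\]
Insert this into the integrals over $J_y$ in \eqref{tau2}. The first term
produces twice the integral in \eqref{tau}. The second produces at most
$2r^2\sum_yL_y^2\nu(J_y)\lesssim\delta^2H$. This proves \eqref{tau}.

\emph{Step 2: the set where $p$ is much smaller than $m$.} Put
$X=\int md^2\dd\tau<\infty$. For $0<\eta\leq\frac12$ let $G=\{p<\eta^2m\}$.
Then
\begin{equation}\label{X}
X\leq\eta^{-2}\int pd^2\dd\tau+\int_Gm\dd\tau.
\end{equation}
On $G$ we have $m\leq q-p\leq t+\varepsilon v\leq t+C\varepsilon\sqrt m$, by
Lemma \ref{pair}. Hence $m\lesssim t+\varepsilon^2$ on $G$. If
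$t\leq\varepsilon^2$, or if $G$ is empty, the last term of \eqref{X} is
$\lesssim\varepsilon^2H$.

Suppose now that $t>\varepsilon^2$ and that $G$ is not empty. On $G$ we then
have $s\leq m\lesssim t\leq2s$. Put $\delta=\sqrt s$. It follows that
$\delta^2\asymp t\leq\varepsilon$, and that
\[
m\lesssim\delta^2,\qquad v\lesssim\delta,\qquad p\lesssim\eta^2\delta^2
\qquad\text{on }G.
\]
Let $u'$ be a minimum point of $W_{a_n}$. By \eqref{shape}, there is an
absolute constant $C_0$ with $|\lambda x-u'|\leq C_0\eta\delta$ on $G$. Taking
one point of $G$, we see that $|u'-u_n|\lesssim\delta$. So
$m\lesssim\delta^2+|\lambda x-u'|^2$ on all of $\bt$, and Lemma \ref{pair}
yields
\[
\delta^2\Bigl(1+\frac{|\lambda x-u'|}\delta\Bigr)^{-4}\lesssim\frac{t^2}m
\lesssim md^2+\varepsilon^2.
\]
If $C_0\eta\leq1$, we conclude from \eqref{tau} that
\[
\int_Gm\dd\tau\lesssim\delta^2\tau(G)
\lesssim\eta^\gamma(X+\varepsilon^2H+\delta^4H)
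\lesssim\eta^\gamma(X+\varepsilon^2H).
\]

Thus, for a sufficiently small absolute $\eta$, the last term of \eqref{X} is
at most $\frac12X+C\varepsilon^2H$ in all cases. The lemma follows with
$D=2\eta^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{super}]
Take $\theta=1/(4D)$. Fix $N$, and let $\nu_n=p_{n+1}\cdots p_N\dd x$. By
telescoping,
\[
\|\Psi_N\|_1=1+\sum_{n=1}^N\int\Psi_{n-1}e_n\dd\nu_n.
\]
By \eqref{split} and Lemmas \ref{drift} and \ref{absorb}, the $n$-th term is at
most $CH_{N-1}\sum_{k\leq n}(2/3)^{n-k}\varepsilon_k\varepsilon_n$. Using
$2\varepsilon_k\varepsilon_n\leq\varepsilon_k^2+\varepsilon_n^2$, we get
\[
\|\Psi_N\|_1\leq1+C_1H_{N-1}\sum_n\varepsilon_n^2
\]
with $C_1$ absolute. If $C_1\varepsilon_*^2\leq\frac12$, induction gives
$H_N\leq2$ for all $N$. Finally, by \eqref{cells} and \eqref{nuarc},
\[
\int\prod_{n\leq N}f(d_n)\dd\mu_a=\int\Psi_N\dd\mu_a^{(N)}\lesssim H_N.\qedhere
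\]
\end{proof}

\section{COCYCLES AND THE LEBESGUE DECOMPOSITION}

We now identify the absolutely continuous part of one Riesz product with
respect to another, and we show that its density is the limit of the cocycle
$Q_N/P_N$. We first check that the set $E$ of \eqref{E} is negligible in the
case treated by Peyri\`ere and by Brown and Moran.

\begin{lemma}\label{ell2}
If $\sum\varepsilon_n^2=\infty$, then $\nu(E)=0$ for every Riesz product $\nu$
on the frequencies $(\lambda_n)$.
\end{lemma}

\begin{proof}
Otherwise $\sum d_n^2$ is bounded on a set $A$ with $\nu(A)>0$. We have
$|d_n|\geq\frac14|p_n-q_n|=\frac14\varepsilon_n|\cos(\lambda_nx+\phi_n)|$ for
suitable $\phi_n$. By \eqref{small2} there is $\eta>0$ such that
$\nu\{|\cos(\lambda_nx+\phi_n)|<\eta\}\leq\frac12\nu(A)$ for all $n$. Then
$\int_Ad_n^2\dd\nu\geq\varepsilon_n^2\eta^2\nu(A)/32$. Summing over $n$ gives a
contradiction.
\end{proof}

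\begin{theorem}\label{main}
Let $\lambda_{n+1}\geq3\lambda_n$, $|a_n|\leq1$ and $|b_n|\leq1$ for all $n$,
and let $E$ be defined by \eqref{E}.
\begin{enumerate}
\item[(i)] The restrictions of $\mu_a$ and $\mu_b$ to $\bt\setminus E$ are
mutually singular.
\item[(ii)] The restrictions of $\mu_a$ and $\mu_b$ to $E$ are equivalent.
\item[(iii)] On $E$, the sequence $Q_N/P_N$ converges in $\mu_a$-measure to the
density $\mathrm{d}\mu_b/\mathrm{d}\mu_a$.
\end{enumerate}
In particular, $\mu_a\ll\mu_b$ if and only if $\mu_a(E)=1$, and
$\mu_a\perp\mu_b$ if and only if $\mu_a(E)=0$.
\end{theorem}

\begin{proof}
(i) Let $\nu=\mu_a\wedge\mu_b$ be the largest measure below both. Since
$p_nq_n=m_n^2(1-d_n^2)$, the Schwarz inequality gives
\[
\int\prod_{n\leq N}(1-d_n^2)^{-1/2}\dd\nu\leq
\Bigl(\int\prod_{n\leq N}\frac{m_n}{p_n}\dd\mu_a\Bigr)^{1/2}
\Bigl(\int\prod_{n\leq N}\frac{m_n}{q_n}\dd\mu_b\Bigr)^{1/2}=1.
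\]
Here we used \eqref{hybrid} for the pairs $(a,c)$ and $(b,c)$. Off $E$, the
integrand on the left increases to $\infty$. Hence $\nu(\bt\setminus E)=0$.

(ii) By Lemma \ref{ell2} we may assume $\sum\varepsilon_n^2<\infty$. Replacing
finitely many $b_n$ by $a_n$ changes neither $E$ nor the null sets of $\mu_b$.
So we may assume that Theorem \ref{super} applies. As $d\to0$,
\[
\log\frac{1+d}{1-d}-\frac2\theta\log f(d)=O(d^2).
\]
Since $p_n/q_n=(1+d_n)/(1-d_n)$, the function
\[
V=\sum_n\Bigl|\log\frac{p_n}{q_n}-\frac2\theta\log f(d_n)\Bigr|
\]
is finite on $E$, except at the zeros of the factors. We have
\[
\frac{P_N}{Q_N}\leq e^V\Bigl(\prod_{n\leq N}f(d_n)\Bigr)^{2/\theta}.
\]
By Theorem \ref{super} and Markov's inequality, it follows that
\begin{equation}\label{tight}
\lim_{T\to\infty}\ \sup_N\ \mu_a\bigl(E\cap\{P_N/Q_N>T\}\bigr)=0.
\end{equation}

Let $F\subset E$ be compact, with $\mu_b(F)=0$. Then
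\[
\mu_a(F)\leq T\int_F\frac{Q_N}{P_N}\dd\mu_a
+\mu_a\bigl(E\cap\{P_N/Q_N>T\}\bigr).
\]
Since $F$ is closed, \eqref{hybrid} shows that the integral tends to $0$ as
$N\to\infty$. So $\mu_a(F)=0$, by \eqref{tight}. By inner regularity,
$\mu_a|_E\ll\mu_b$. The definition of $E$ is symmetric in $a$ and $b$, so (ii)
follows.

(iii) By (ii), $\mu_b=\varphi\mu_a$ on $E$, with $0<\varphi<\infty$. By Lusin's
theorem it suffices to work on a compact set $F\subset E$ on which $\varphi$ is
continuous. Put $Y_N=Q_N/(\varphi P_N)$. The functions $\chi_F/\varphi$ and
$\chi_F$ are bounded and upper semicontinuous. So \eqref{hybrid}, for the pairs
$(a,b)$ and $(b,a)$, gives
\begin{gather*}
\limsup_N\int_FY_N\dd\mu_a\leq\int_F\frac1\varphi\dd\mu_b=\mu_a(F),\\
\limsup_N\int_FY_N^{-1}\dd\mu_a=\limsup_N\int_F\frac{P_N}{Q_N}\dd\mu_b
\leq\mu_a(F).
\end{gather*}
Hence the nonnegative functions $Y_N+Y_N^{-1}-2$ tend to $0$ in
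$L^1(F,\mu_a)$. So $Y_N\to1$ in measure on $F$.
\end{proof}

\begin{remark}\label{mid}
Since $(p_n-m_n)/(p_n+m_n)=d_n/(2+d_n)$, the pairs $(a,b)$ and $(a,c)$ define
the same set $E$. So $\mu_a\perp\mu_b$ is also equivalent to $\mu_c(E)=0$.
\end{remark}

\begin{remark}\label{random}
For completeness, we deduce the random dichotomy of \cite{KS} in the form
\eqref{KS}. Let $z$ be one of the sequences $a,b,c$. The average over $\omega$
of a tail of $\mu_{z,\omega}$ is Haar measure. So, under the probability measure
$\mathrm{d}\mu_{z,\omega}(x)\dd\omega$, the variables $\lambda_nx+\omega_n$ are
independent, with densities $W_{z_n}$. The randomized $d_n^2$ are then
independent and bounded. Their sum is almost surely finite if the sum of their
means is finite, and almost surely infinite otherwise. For $z=c$ the $n$-th
mean is $\int m_nd_n^2\dd x$, and for $z=a,b$ it is at most twice this number.
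The integral is $\gtrsim\varepsilon_n^2$, so by Lemma \ref{pair} it is
$\asymp\varepsilon_n^2+t_n^2/\sqrt{s_n}$. Now apply Theorem \ref{main} and
Remark \ref{mid}.
\end{remark}

\section{DIVISIBLE FREQUENCIES}\label{Div}

In this section $B_n=\lambda_{n+1}/\lambda_n$ is an integer for every $n$. This
is the setting of the random walk described in the introduction. The criterion
reduces to a series with terms
\begin{equation}\label{hn}
h_n=\int d_n^2\dd\mu_a=\int p_nd_n^2\dd\mu_a^{(n)}.
\end{equation}
The two integrals agree because $p_nd_n^2\mu_a^{(n)}$ has its frequencies in
$\lambda_n\bz$, while $P_{n-1}$ has mean $1$ and degree less than $\lambda_n$.
Thus the tail $\mu_a^{(n)}$ takes the place that Haar measure has in the random
problem. The zero-one law in the next proof is the well known ergodicity of
these products (see \cite{BM}, \cite{Par}); the new point is the series.

\begin{theorem}\label{divisible}
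If $\sum h_n<\infty$, then $\mu_a\sim\mu_b$. If $\sum h_n=\infty$, then
$\mu_a\perp\mu_b$.
\end{theorem}

\begin{proof}
The set $E$ is invariant under translation by $2\pi/\lambda_{n+1}$, for every
$n$. So $\chi_E\mu_b^{(n)}$ has its frequencies in $\lambda_{n+1}\bz$. For a
polynomial $F$ of degree at most $\lambda_{n+1}/2$, we get
\[
\int_EF\dd\mu_b=\mu_b^{(n)}(E)\int FQ_n\dd x=\mu_b^{(n)}(E)\int F\dd\mu_b.
\]
Taking $F=1$ gives $\mu_b^{(n)}(E)=\mu_b(E)$. Hence
$\chi_E\mu_b=\mu_b(E)\mu_b$, and $\mu_b(E)$ is $0$ or $1$. If
$\sum h_n<\infty$, then $\mu_a(E)=1$. By Theorem \ref{main}, $\mu_b(E)>0$. So
$\mu_b(E)=1$ and $\mu_a\sim\mu_b$.

Suppose $\sum h_n=\infty$. By Lemma \ref{ell2} we may assume
$\sum\varepsilon_n^2<\infty$. Put $G_n=p_nd_n^2$. Then
$0\leq G_n\leq\varepsilon_n$, so $h_n\leq\varepsilon_n$. As in Lemma
\ref{regular}(i), $\|G_n'\|_1\lesssim\varepsilon_n\lambda_n$. For $k<n$ we can
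drop the factor $P_{k-1}$ as in \eqref{hn}, and we obtain
\[
\int d_k^2(d_n^2-h_n)\dd\mu_a=\int G_k\dd\sigma,\qquad
\sigma=p_{k+1}\cdots p_{n-1}(G_n-h_np_n)\mu_a^{(n)}.
\]
The measure $(G_n-h_np_n)\mu_a^{(n)}$ has total mass $0$ and frequencies in
$\lambda_n\bz$. So $\sigma$ has no frequency of modulus less than
$\lambda_n/2$. Also $|\sigma|\lesssim2^{n-k}\varepsilon_n\mu_a^{(n)}$. By Lemma
\ref{gap}, the covariance of $d_k^2$ and $d_n^2$ is
$O((2/3)^{n-k}\varepsilon_k\varepsilon_n)$.

Since $d_n^4\leq d_n^2$, the variance of $\sum_{n\leq N}d_n^2$ is at most
$\sum_{n\leq N}h_n+C\sum_n\varepsilon_n^2$. Its mean $\sum_{n\leq N}h_n$ tends
to infinity. Chebyshev's inequality gives $\mu_a(E)=0$.
\end{proof}

In the two examples below, $0\leq\varepsilon_n\leq1$ and
$b_n=(1-\varepsilon_n)a_n$, with $|a_n|=1$. Then $s_n=\varepsilon_n/2$ and
$t_n=\varepsilon_n$, so \eqref{KS} says that $\sum\varepsilon_n^{3/2}<\infty$.

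\begin{example}\label{minus}
Let $a_n=-1$ for all $n$. Every zero of $p_n$ is also a zero of $p_{n+1}$. The
quotient $p_{n+1}/p_n$ is $B_n$ times a Fej\'er kernel in the variable
$\lambda_nx$. It has mean $B_n$ and degree less than $\lambda_{n+1}$. Since
$p_nd_n^2\leq\varepsilon_n^2/p_n$,
\[
h_n\leq\varepsilon_n^2\int\frac{p_{n+1}}{p_n}\dd\mu_a^{(n+1)}
=B_n\varepsilon_n^2.
\]
So $\mu_a\sim\mu_b$ whenever $\sum B_n\varepsilon_n^2<\infty$. For
$\lambda_n=4^n$, this and Lemma \ref{ell2} show that $\mu_a\sim\mu_b$ if and
only if $\sum\varepsilon_n^2<\infty$.
\end{example}

\begin{example}\label{plus}
Let $\lambda_n=4^n$ and $a_n=1$ for all $n$. At a zero of $p_n$, all later
factors now take their maximum. In the variable $u=4^nx-\pi$,
\[
p_n=1-\cos u,\qquad q_n-p_n=\varepsilon_n\cos u,\qquad
p_n+q_n\asymp\varepsilon_n+|u|^2.
\]
The image of $\mu_a^{(n)}$ is the measure $\rho_0$ of Lemma \ref{rho}, with
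$B=4$. By that lemma, $\rho_0(I(0,r))\asymp r^{1/2}$ for $0<r\leq\pi$. Let
$\varepsilon_n>0$. Summing over dyadic ranges of $|u|$,
\[
h_n\lesssim\int\frac{\varepsilon_n^2}{\varepsilon_n+|u|^2}\dd\rho_0(u)
\lesssim\varepsilon_n^{5/4}.
\]
For a small absolute $\eta>0$, the set
$\{\eta\sqrt{\varepsilon_n}\leq|u|\leq\sqrt{\varepsilon_n}\}$ has $\rho_0$-mass
$\gtrsim\varepsilon_n^{1/4}$, and on it $p_nd_n^2\gtrsim\varepsilon_n$. Thus
$h_n\asymp\varepsilon_n^{5/4}$. The measures are equivalent if
$\sum\varepsilon_n^{5/4}<\infty$, and singular otherwise.
\end{example}

\begin{corollary}
Both implications in \eqref{fan} fail for $\lambda_n=4^n$.
\end{corollary}

\begin{proof}
In Example \ref{plus} with $\varepsilon_n=n^{-3/4}$, condition \eqref{KS} holds
and $\mu_a\perp\mu_b$. In Example \ref{minus} with $\varepsilon_n=n^{-2/3}$,
condition \eqref{KS} fails and $\mu_a\sim\mu_b$. Now use Remark \ref{random}.
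\end{proof}

\section{GAP CONDITIONS}

We return to general frequencies, and ask what can be said from their growth
alone. Let $\nu_n$ be the Riesz product obtained from $\mu_a$ by replacing $a_n$
by $0$. Then $\mu_a=p_n\nu_n$ and $p_n\leq2m_n$. By Lemma \ref{pair},
\begin{equation}\label{mean}
\int d_n^2\dd\mu_a\lesssim\varepsilon_n^2
+t_n^2\int\frac{\mathrm{d}\nu_n}{s_n+v_n^2}.
\end{equation}
The same holds with $b$ in place of $a$. The first theorem contains the
conditions of Brown, Moran and Ritter and of Parreau quoted in the introduction,
since each of them implies $\sum(\varepsilon_n^2+t_n^2/s_n)<\infty$.

\begin{theorem}\label{lp}
Suppose $\lambda_{n+1}\geq B\lambda_n$ for all $n$, where $B\geq3$, and put
$\gamma=1-\log_B2$. If
\[
\sum_n\bigl(\varepsilon_n^2+t_n^2s_n^{\gamma/2-1}\bigr)<\infty,
\]
then $\mu_a\sim\mu_b$. In particular, $\mu_a\sim\mu_b$ whenever
$a-b\in\ell^\alpha$, where $\alpha=\frac12(3-\log_B2)$.
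\end{theorem}

\begin{proof}
Apply \eqref{small2} to $\nu_n$ and sum over dyadic ranges of $v_n$. The last
integral in \eqref{mean} is $\lesssim s_n^{\gamma/2-1}$. So $\sum d_n^2$ is
integrable for $\mu_a$, and likewise for $\mu_b$. Theorem \ref{main} gives
$\mu_a\sim\mu_b$. For the last statement, note that $\alpha=1+\gamma/2<2$.
Since $t_n\leq\min(\varepsilon_n,2s_n)$, we have
$t_n^2s_n^{\gamma/2-1}\leq2\varepsilon_n^\alpha$.
\end{proof}

\begin{theorem}\label{cube}
\textup{(i)} Suppose $\sum(\lambda_n/\lambda_{n+1})^3<\infty$. Then
$\mu_a\sim\mu_b$ if \eqref{KS} holds, and $\mu_a\perp\mu_b$ otherwise.

\textup{(ii)} Suppose $\sum(\lambda_n/\lambda_{n+1})^3=\infty$, and that
$\lambda_n$ divides $\lambda_{n+1}$ for all $n$. Then there are $a$ and $b$
with $\mu_a\sim\mu_b$ for which \eqref{KS} fails.
\end{theorem}

\begin{proof}
(i) Put $r_n=\lambda_n/\lambda_{n+1}$. By Lemma \ref{ell2} we may assume
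$\sum\varepsilon_n^2<\infty$. By \eqref{cut},
\[
\int e^{ik\lambda_nx}\dd\nu_n=\int e^{ik\lambda_nx}P_{n-1}\dd x=0,\quad
(0<|k|\leq1/(2r_n)).
\]
Apply Lemma \ref{gap}(i) to the image of $\nu_n$ under $x\mapsto\lambda_nx$. It
gives $\nu_n\{v_n\leq\eta\}\lesssim\eta+r_n$ for all $\eta>0$. By \eqref{mean},
\[
\int d_n^2\dd\mu_a\lesssim\varepsilon_n^2+\frac{t_n^2}{\sqrt{s_n}}
+\frac{t_n^2r_n}{s_n}.
\]
The last term is at most $t_n^2/\sqrt{s_n}$ if $r_n\leq\sqrt{s_n}$, and at most
$4s_nr_n\leq4r_n^3$ otherwise. The same bound holds for $\mu_b$. So \eqref{KS}
implies $\mu_a(E)=\mu_b(E)=1$.

Now suppose that \eqref{KS} fails. Let $S=\{n\mid\sqrt{s_n}\geq8r_n\}$. Outside
$S$ we have $t_n^2/\sqrt{s_n}\leq4s_n^{3/2}\lesssim r_n^3$. Hence
$\sum_{n\in S}t_n^2/\sqrt{s_n}=\infty$. For $n\in S$ put
\[
Z_n(x)=\Bigl(\frac{t_n}{4s_n}\Bigr)^2\kappa_{M_n}(\lambda_nx-u_n),\qquad
M_n=\lceil s_n^{-1/2}\rceil,
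\]
and put $Z_n=0$ otherwise. Then $0\leq Z_n\leq\frac14$. The polynomial
$(1-Z_n)m_n$ has its frequencies in $\lambda_n\bz$, and its degree is at most
$\frac14\lambda_{n+1}+\lambda_n\leq\frac7{12}\lambda_{n+1}$. So the product of
the first $n$ of these polynomials has degree less than $\lambda_{n+1}$. It
follows that
\[
\int\prod_{n\leq N}(1-Z_n)\dd\mu_c=\int\prod_{n\leq N}(1-Z_n)m_n\dd x
=\prod_{n\leq N}\Bigl(1-\int Z_nm_n\dd x\Bigr).
\]
For $n\in S$ we have
$\int Z_nm_n\dd x\geq s_n\int Z_n\dd x\gtrsim t_n^2/\sqrt{s_n}$. So the right
side tends to $0$, and $\sum Z_n=\infty$ holds $\mu_c$-a.e. By \eqref{kernel}
and Lemma \ref{pair},
\[
Z_n\lesssim\frac{t_n^2}{m_n^2}\lesssim d_n^2+\frac{\varepsilon_n^2}{m_n}.
\]
Since $\int m_n^{-1}\dd\mu_c=1$, the series $\sum\varepsilon_n^2/m_n$ converges
$\mu_c$-a.e. Hence $\mu_c(E)=0$, and Remark \ref{mid} applies.

(ii) In Example \ref{minus} take $\varepsilon_n=B_n^{-2}T_n^{-2/3}$, where
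$T_n=1+\sum_{k\leq n}B_k^{-3}\to\infty$. By the Abel--Dini theorem,
$\sum B_n\varepsilon_n^2=\sum B_n^{-3}T_n^{-4/3}$ converges, and
$\sum\varepsilon_n^{3/2}=\sum B_n^{-3}T_n^{-1}$ diverges.
\end{proof}

\section{FAILURE OF THE DICHOTOMY}\label{Dic}

Examples \ref{minus} and \ref{plus} show that equivalence depends on the values
of the later factors at the zeros of an earlier one. Without divisibility,
these values may vary with the position of the zero on the circle. Indeed, if
$B^nx=0$ in $\bt$, then $1+\cos(B^{n+k}+1)x=1+\cos x$ for every $k\geq1$. The
next theorem exploits this.

Fix an integer $B\geq3$, a number $\beta\geq\frac23$, and $\zeta\in\{0,1\}$. If
$\zeta=1$, assume $B\geq4$. Define
\begin{align*}
\lambda_n&=B^n,& a_n&=-1,& b_n&=-(1-j^{-\beta}),& &\text{if }n=j^2;\\
\lambda_n&=B^n+\zeta,& a_n&=1,& b_n&=1,& &\text{if $n$ is not a square}.
\end{align*}
Then $\lambda_{n+1}\geq3\lambda_n$ for all $n$.

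\begin{theorem}\label{family}
Put $w_0=B^{3-2/\beta}\geq1$. Up to a set which is null for both $\mu_a$ and
$\mu_b$,
\[
E=\{x\in\bt\mid1+\cos\zeta x<w_0\}.
\]
\end{theorem}

\begin{proof}
Put $\delta_j=j^{-\beta/2}$, $M_j=\lceil1/\delta_j\rceil$ and
$Z_j(x)=\frac12\kappa_{M_j}(B^{j^2}x)$. For $n=j^2$ and $u=B^nx$ we have
$|d_n|\asymp\delta_j^2|\cos u|/(\delta_j^2+|u|^2)$. Hence
$d_n^2+\delta_j^4\asymp Z_j$. The other $d_n$ vanish, and
$\sum\delta_j^4<\infty$. So $E=\{\sum Z_j<\infty\}$.

Let $\mu$ be either $\mu_a$ or $\mu_b$. Denote its partial products by $R_n$,
and write its factor with index $j^2$ as $U_j(B^{j^2}x)$. With $\rho_\phi$ as
in Lemma \ref{rho}, define
\[
A_j(x)=\frac12\int\kappa_{M_j}(u)U_j(u)\dd\rho_{\zeta x}(u).
\]
Since $U_j\rho_{\zeta x}$ is a probability measure, $0\leq A_j\leq\frac12$.

\emph{Step 1: $A_j$ acts as a conditional expectation of $Z_j$.} We claim that,
for all large $j$, the function $A_j$ is a polynomial of degree at most $j$,
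and that for every polynomial $F$
\begin{equation}\label{cond}
\int FZ_j\dd\mu=\int FA_j\dd\mu,\quad(\deg F\leq\tfrac14B^{j^2}).
\end{equation}
Let $n=j^2$, and expand
\[
\Gamma(u,x):=\frac12\kappa_{M_j}(u)U_j(u)
\prod_{l=1}^j\bigl(1+\cos(B^lu+\zeta x)\bigr)=\sum_k\Gamma_k(x)e^{iku}.
\]
Each $\Gamma_k$ has degree at most $j$. For large $j$ we have
$2M_j\leq\frac12B^{j+1}$. Then \eqref{cut}, applied to $\rho_{\zeta x}$, shows
that $A_j=\Gamma_0$. Also $\deg(FZ_j)\leq2M_jB^n\leq\frac12\lambda_{n+j+1}$,
and none of $n+1,\dots,n+j$ is a square. So \eqref{cut}, applied to $\mu$,
gives
\[
\int FZ_j\dd\mu=\int FZ_jR_{n+j}\dd x=\int F(x)R_{n-1}(x)\Gamma(B^nx,x)\dd x.
\]
For large $j$, the degree of $FR_{n-1}\Gamma_k$ is at most
$\frac34B^n+j<B^n$. So only $k=0$ contributes, and the last integral is
$\int FA_jR_{n-1}\dd x$. Since $\deg(FA_j)\leq\frac12\lambda_n$, one more use
of \eqref{cut} proves \eqref{cond}.

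\emph{Step 2: $E=\{\sum A_j<\infty\}$ up to a $\mu$-null set.} Fix a large
$j_0$. For either choice of signs put
\[
\Pi_j=\prod_{j_0\leq k\leq j}(1\pm Z_k)(1\mp A_k),\qquad\Pi_{j_0-1}=1.
\]
For $j\geq j_0$, the polynomial $F=\Pi_{j-1}(1\mp A_j)$ has degree at most
$j(2M_jB^{(j-1)^2}+j)\leq\frac14B^{j^2}$. By \eqref{cond},
\[
\int\Pi_j\dd\mu=\int\Pi_{j-1}(1-A_j^2)\dd\mu\leq\int\Pi_{j-1}\dd\mu.
\]
By Fatou's lemma, $\liminf\Pi_j<\infty$ $\mu$-a.e., for both choices of signs.
At such a point, the upper signs show that $\sum A_j<\infty$ implies
$\sum Z_j<\infty$. The lower signs give the converse.

\emph{Step 3: the size of $A_j$.} Fix $x$, and put $w=1+\cos\zeta x$. Constants
may now depend on everything except $j$. Let $K\geq0$ be the integer with
$B^{-K}\leq\delta_j<B^{1-K}$. By \eqref{kernel} and \eqref{shape},
$\kappa_{M_j}(u)U_j(u)\lesssim\delta_j^4/(\delta_j^2+|u|^2)$.

Suppose $w<w_0$, and choose $w'$ with $\max(w,1/B)<w'<w_0$. By Lemma \ref{rho},
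\[
A_j(x)\lesssim\delta_j^4\sum_{k=0}^KB^{2k}\rho_{\zeta x}(I_k)
\lesssim\delta_j^4(Bw')^K\lesssim\delta_j^{\,3-\log_Bw'}.
\]
Since $3-\log_Bw'>2/\beta$, the series $\sum A_j(x)$ converges. By Step 2, $E$
contains almost every point of $\{w<w_0\}$, for both measures.

Suppose $w\geq w_0$, and take $\mu=\mu_b$, so that $U_j\geq\delta_j^2$. We have
$w>\pi/B$, because either $w\geq1$ and $B\geq4$, or $w=2$. By Lemma \ref{rho},
\[
A_j(x)\gtrsim\delta_j^2\rho_{\zeta x}(I_K)\gtrsim\delta_j^2(w_0/B)^K
\gtrsim\delta_j^{\,3-\log_Bw_0}=\frac1j.
\]
By Step 2, the set $E\cap\{w\geq w_0\}$ is $\mu_b$-null. By Theorem
\ref{main}(ii), it is also $\mu_a$-null.
\end{proof}

\begin{corollary}
The Riesz products \eqref{half} are equivalent on $\{\cos x<0\}$ and mutually
singular on $\{\cos x\geq0\}$. On the whole circle they are not mutually
singular, and neither is absolutely continuous with respect to the other. The
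same holds with $4$ replaced by any larger integer.
\end{corollary}

\begin{proof}
Take $\zeta=1$ and $\beta=\frac23$, so that $w_0=1$, and apply Theorems
\ref{family} and \ref{main}. Since $\lambda_1\geq4$, the function $\cos x$ has
mean $0$ for both measures. They have no atoms, so both give positive mass to
both open half circles.
\end{proof}

\begin{corollary}\label{sharp}
Let $B\geq3$ be an integer, $\lambda_n=B^n$, and $\alpha=\frac12(3-\log_B2)$.
There are $a$ and $b$ such that $\mu_a\perp\mu_b$, although
$a-b\in\ell^{\alpha'}$ for every $\alpha'>\alpha$.
\end{corollary}

\begin{proof}
Take $\zeta=0$ and $\beta=1/\alpha>\frac23$. Then $w_0=2$, so $\mu_a(E)=0$ by
Theorem \ref{family}. The nonzero values of $|a_n-b_n|$ are $j^{-1/\alpha}$,
$j\geq1$.
\end{proof}

\end{document}
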